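\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Lem}{Lemma}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{PropDef}[Lem]{Proposition/Definition}
\newtheorem{ThmDef}[Lem]{Theorem/Definition}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Exa}{Example}

\newcommand{\dN}{\mathbb N}
\newcommand{\dP}{\mathbb P}
\newcommand{\dC}{\mathbb C}
\newcommand{\dR}{\mathbb R}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Finite Real Curves with Prescribed Nodes]{Finite Real Curves with
Prescribed Nodes\\ on Algebraic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14P25, 14H20}
\keywords{finite real curves, solitary nodes, nonnegative polynomials}

\begin{abstract}
Let $X$ be a smooth real projective surface with a real point, and let $L$ be
an ample line bundle. We determine asymptotically which numbers of real and
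imaginary nodes occur on irreducible curves in $|2kL|$ with only finitely many
real points. Up to $o(k^2)$, the only restrictions are the genus formula and
an inequality of Petrovsky type.

In particular, the maximum number of real points on such a curve of genus
$g\approx\gamma k^2L^2$, $0<\gamma<2$, is approximately
$\min(1+\gamma,2-\gamma)\,k^2L^2$. This answers asymptotically, on every
surface, a question studied by Brugall\'e, Degtyarev, Itenberg and Mangolte.
The examples are glued from three kinds of polynomials, the main one being
the norm of a polynomial in almost separated variables.

An appendix contains an application to cubature formulas on the sphere.
\end{abstract}

\maketitle

\section{Introduction}

A node of a real curve is a crossing of two real branches, a solitary real
point, or one of a pair of imaginary nodes. For irreducible plane curves,
Shustin \cite{Shu93} showed that the numbers of nodes of these three kinds are
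restricted only by the genus formula.

The problem changes if the curve is \emph{finite}, i.e.\ if it has only
finitely many real points. A finite plane curve of degree $2k$ is the zero set
of a nonnegative form. By Petrovsky's inequality \cite{Pet} it has at most
$\frac32k(k-1)+1$ real points. Choi, Lam and Reznick \cite{CLR} noted this
bound, which is attained for $k\le3$, and gave examples with about
$\frac{10}{9}k^2$ points. Brugall\'e, Degtyarev, Itenberg and Mangolte
\cite{BDIM} improved this to about $\frac43k^2$. They also asked how the
answer depends on the genus and on the ambient surface. In the plane, they
proved the upper bound $k^2+g+1$ for irreducible curves of geometric genus
$g$ and showed that it is sharp when $g$ is small compared with $k$. They
extended some of their results to other surfaces, mainly ruled ones.

We treat all surfaces and the whole range of genera. Throughout, $X$ is a
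smooth, geometrically connected, real projective surface with
$X(\dR)\ne\emptyset$, and $L$ is a real ample line bundle. A real section of
the square of a line bundle has a well-defined sign at each real point, so it
makes sense to call it nonnegative. Suppose that an irreducible finite nodal
curve in $|2kL|$ has $r$ real points and $s$ pairs of imaginary nodes. Its
real points are solitary nodes, and
\begin{equation}\label{eqnNec}
 r+2s\le 2k^2L^2+O(k),\qquad 2r+2s\le 3k^2L^2+O(k),
\end{equation}
see section \ref{secUpper}. Our main result is the converse:

\begin{Thm}\label{thmMain}
Let $\varepsilon>0$, and let $U\subset X(\dR)$ be open and nonempty. For all
sufficiently large $k$ and all integers $r,s\ge0$ with
\[
 r+2s\le(2-\varepsilon)k^2L^2,\qquad 2r+2s\le(3-\varepsilon)k^2L^2,
\]
there is a nonnegative section of $L^{2k}$ which defines an irreducible nodal
curve with exactly $r$ real points and exactly $s$ pairs of imaginary nodes.
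The real points lie in $U$, and the nodes impose independent conditions on
$H^0(L^{2k})$.
\end{Thm}

Let $\delta_g(k)$ be the maximum number of real points on an irreducible
finite nodal curve of genus $g$ in $|2kL|$. If $g/(k^2L^2)\to\gamma\in(0,2)$,
we obtain (corollary \ref{corDelta}):
\begin{equation}\label{eqnDelta}
 \delta_g(k)=\bigl(\min(1+\gamma,\,2-\gamma)+o(1)\bigr)\,k^2L^2 .
\end{equation}
The largest value occurs for $\gamma=\frac12$. Table \ref{tabOverview} shows
what it means for some familiar spaces of functions. Our results are
asymptotic; we do not determine $\delta_g(k)$ for individual $k$.

\begin{table}[htbp]
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
 functions & two squares & our curves & upper bound\\
 \hline
 degree $2k$ on the sphere $S^2$ & $\le2k^2$ & $\approx3k^2$ & $3k^2-2k+2$\\
 trigonometric, bidegree $(k,k)$ & $\le2k^2$ & $\approx3k^2$ & $3k^2-2k+2$\\
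 sections of $L^{2k}$ on $X$ & $\le k^2L^2$ & $\approx\frac32k^2L^2$
   & $\frac32k^2L^2+O(k)$
\end{tabular}
\end{center}
\caption{The number of zeros of a nonnegative function with finitely many
zeros. The second column is B\'ezout's bound for a sum of two coprime
squares.}
\label{tabOverview}
\end{table}

Sections \ref{secSquares} to \ref{secN} describe three families of
polynomials in two variables, one for each nonzero vertex of the polygon given
by (\ref{eqnNec}). We glue them in sections \ref{secBlocks} and
\ref{secGlue}, and move the result to $X$ in section \ref{secX}.

\section{Sums of Two Squares}\label{secSquares}

We first fix some terms. A \emph{node} of a function is a nondegenerate
critical point with critical value $0$. At a real node of a nonnegative
function the Hessian is positive definite. A set is \emph{invariant} if it is
stable under complex conjugation. A finite set is \emph{independent} for a
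space of sections if the values at its points can be prescribed arbitrarily. A
polynomial \emph{of bidegree $(m,n)$} has degree at most $m$ in $x$ and at most
$n$ in $y$; we also regard it as a section of $\cO(m,n)$ on
$\dP^1\times\dP^1$.

The classical way to get a finite curve is to take the union of a complex
curve $A=0$ with its conjugate. Its equation $A\bar A$ is a sum of two
squares.

\begin{Exa}\label{exaQ}
The polynomial
\[
 Q_{a,b}:=\prod_{j=1}^a(x^2+j^2)\cdot\prod_{j=1}^b(y^2+j^2)
\]
of bidegree $(2a,2b)$ has no real zero on $\dP^1\times\dP^1$. It has $4ab$
imaginary nodes.\hfill$\Box$
\end{Exa}

To have real points as well, we use a rational Harnack curve (see \cite{KO})
with a rotated real structure. Counting its real points amounts to
intersecting two lemniscates, a problem studied in \cite{OP}.

\begin{PropDef}\label{propR}
Let $a,b\ge1$. There is a reduced nonnegative polynomial $\mathbf{R_{a,b}}$ of
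bidegree $(2a,2b)$ with $2ab$ real nodes and $2(a-1)(b-1)$ imaginary nodes, all
in $(\dC^*)^2$, and with no other real zero on $\dP^1\times\dP^1$.
\end{PropDef}

\begin{proof}
Put $u=(1+t)/(1-t)$ and $\varphi(t)=(i\,t^b,\,i\,u^a)$. The two numbers $|t|$
and $|u|$ determine $t$ up to conjugation. So the only identifications made by
$\varphi$ are $\varphi(t)=\varphi(\bar t)$ for nonreal $t$ with $t^b$ and $u^a$
real.

In the upper half-plane, the level sets of $\arg u$ are the circular arcs from
$-1$ to $1$. Each of them meets each ray from $0$ exactly once. Hence
$(\arg t,\arg u)$ maps the upper half-plane bijectively onto $(0,\pi)^2$, and
there are $(a-1)(b-1)$ identified pairs. In particular, $\varphi$ is birational
onto a curve $A=0$ of bidegree $(a,b)$.

For nonreal $t$, the logarithmic slope
\[
 \frac{d\log y}{d\log x}=\frac ab\cdot\frac{2}{t^{-1}-t}
\]
is not real, and it takes conjugate values at $t$ and $\bar t$. So the
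identified pairs give nodes of $A$. Their coordinates are purely imaginary and
nonzero.

Likewise, there are $2ab$ values of $t$ for which $t^b$ and $u^a$ are nonzero
and purely imaginary. They give $2ab$ distinct real points at which $A=0$ is
smooth with nonreal tangent. The curves $A=0$ and $\bar A=0$ cross
transversally there, and by B\'ezout's theorem they meet nowhere else. We set
$R_{a,b}:=A\bar A$.
\end{proof}

\section{Adaptation to Norms}\label{secNorm}

The product $A\bar A$ is a norm from $\dR(\sqrt{-1})$. To get more real points
we replace $\sqrt{-1}$ by $\sqrt x$. For $A\in\dR[t,y]$, define
$N\in\dR[x,y]$ by
\begin{equation}\label{eqnNorm}
 N(t^2,y)=A(t,y)\,A(-t,y).
\end{equation}
Then $N(-\tau^2,y)=|A(i\tau,y)|^2$ for real $\tau,y$. If $A$ is nonnegative,
$N$ is therefore nonnegative on both half-planes $x\le0$ and $x\ge0$. It has
two kinds of real zeros:
\begin{itemize}
\item the zeros of $A$ with $t$ and $y$ real;
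\item the zeros of $A$ with $t$ purely imaginary and $y$ real.
\end{itemize}

To control both kinds, we take $A$ in almost separated variables. As in
Chmutov's nodal surfaces \cite{Chm}, the number of zeros is then a product of
counts in one variable. The variable $y$ requires the following lemma. Its
proof uses the product formula for rational interpolation of a square root
which is known from Newman's work \cite{New}.

\begin{Lem}\label{lemgh}
Let $l\ge1$ and $p(y):=(y-2i)^2+1$. There are polynomials $g=g_0+ig_1$ and
$h=h_0+ih_1$ of degrees $l+1$ and $l$, with $g_j,h_j\in\dR[y]$, such that:
\begin{enumerate}
\item $g$ and $h$ have no real zeros, and $\log|p\,h^2/g^2|$ has $4l+2$ simple
real zeros.
\item $g_0$ has $l+1$ simple real zeros, $h_0$ has $l$ simple real zeros, and
they have no zero in common.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose distinct $w_1,\dots,w_{2l+1}\in(1,3)$ and write
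\[
 \prod_j(w_j+w)=E(w^2)+w\,O(w^2).
\]
The polynomials $E$ and $O$ have degree $l$ and positive coefficients. For real
$y$, put $w(y)=\sqrt{(y^2+9)/(y^2+1)}$. Then
\[
 \alpha:=(y^2+1)^{l+1}E(w(y)^2),\qquad \beta:=(y^2+1)^{l}\,O(w(y)^2)
\]
are positive polynomials of degrees $2l+2$ and $2l$. As $p=(y-i)(y-3i)$, we
have $|p|=(y^2+1)w(y)$, so
\[
 \alpha-|p|\beta=(y^2+1)^{l+1}\prod_j\bigl(w_j-w(y)\bigr).
\]
This function has $4l+2$ simple real zeros. Write $\alpha=|g|^2$ and
$\beta=|h|^2$, where all zeros of $g$ and $h$ lie in the upper half-plane. This
gives (1).

On the real line, $\arg g$ and $\arg h$ have positive derivative and increase
by $(l+1)\pi$ and $l\pi$. So (2) holds after multiplying $g$ and $h$ by general
constants of modulus one.
\end{proof}

\section{The Polynomials $N_{a,b}$}\label{secN}

Part (1) of lemma \ref{lemgh} will be used for imaginary $t$ and part (2) for
real $t$. We pass from one to the other by means of a polynomial $c(t)$ whose
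degree is negligible.

\begin{ThmDef}\label{thmN}
Let $\eta>0$. There exist $a,b$, both arbitrarily large, and a nonnegative
polynomial $\mathbf{N_{a,b}}$ of bidegree $(2a,2b)$ with at least
$(3-\eta)(a+1)(b+1)$ nodes in $\dR^2$.
\end{ThmDef}

\begin{proof}
Fix $l\ge1$ and $0<\kappa<\frac12$. With $g,h$ from lemma \ref{lemgh} and
$c\in\dC$, put
\[
 g^c:=g_0+cg_1,\quad h^c:=h_0+ch_1,\quad p^c:=(y-2c)^2+1,\quad
 \Psi(c,y):=\frac{p^c\,(h^c)^2}{(g^c)^2}.
\]
For $c=i$ we recover $g,h,p$. So for $c$ in a small disc around $i$, the
function $\log|\Psi(c,y)|$ has $4l+2$ simple real zeros $y_m(c)$ which depend
smoothly on $c$.

By the Weierstrass approximation theorem there is a real polynomial $q$ such
that $\tau(1+\tau^2)q(-\tau^2)$ is as close to $1$ as we like on
$I:=[\kappa,1/\kappa]$. Hence we can choose $q$ so that
\[
 c(t):=t(1-t^2)q(t^2)
\]
maps $iI$ into the disc. Note that $c(\pm1)=0$. Choose an interval
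$J\subset[\frac12,2]$ around $1$ with the following property: for $t,t'\in
J\cup(-J)$, the polynomials $g^{c(t)}$ and $h^{c(t')}$ have $l+1$ and $l$
simple real zeros, none of them in common.

These data are now fixed. Let $n$ be large, take distinct
$t_1,\dots,t_n\in J$, and put $S(t):=\prod_j(t-t_j)$ and
\begin{equation}\label{eqnA}
 A(t,y):=S(-t)^2\,\bigl(g^{c(t)}\bigr)^2
        +S(t)^2\,p^{c(t)}\,\bigl(h^{c(t)}\bigr)^2 .
\end{equation}
This is a nonnegative real polynomial. Its norm $N$, defined by
(\ref{eqnNorm}), is nonnegative of bidegree $(2a,2b)$, where
\[
 a=n+2\deg c,\qquad b=2l+2 .
\]

\emph{Nodes with $x>0$.} Let $y_0$ be a zero of $g^{c(t_j)}$. Near $(t_j,y_0)$,
$A$ is the sum of the squares of $S(-t)g^{c(t)}$ and
$S(t)\sqrt{p^{c(t)}}\,h^{c(t)}$. These two functions vanish at $(t_j,y_0)$ and
have independent differentials, so $A$ has a node there. Moreover,
$A(-t_j,y_0)>0$ because $h^{c(-t_j)}(y_0)\ne0$. As $x=t^2$ is a local
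coordinate, $N$ has a node at $(t_j^2,y_0)$. In the same way, each zero of
$h^{c(-t_j)}$ gives a node of $N$ on the line $x=t_j^2$. We get $n(2l+1)$
distinct nodes.

\emph{Nodes with $x<0$.} For $\tau\in I$ we have
\[
 \frac{S(i\tau)^2}{S(-i\tau)^2}=e^{-i\theta(\tau)},\qquad
 \theta(\tau):=4\sum_{j=1}^n\arctan\frac{\tau}{t_j}.
\]
Near the arc $y=y_m(c(i\tau))$, the function $A(i\tau,y)$ is therefore a
nowhere vanishing multiple of $1+e^{-i\theta(\tau)}\Psi(c(i\tau),y)$. On this
arc, $\Psi=e^{i\phi_m(\tau)}$ with a smooth real function $\phi_m$ which does
not depend on $n$. The zeros of $A$ on the arc are the solutions of
\begin{equation}\label{eqnPhase}
 \phi_m(\tau)-\theta(\tau)\equiv\pi \pmod{2\pi}.
\end{equation}

On $I$, the derivative $\theta'$ is at least a positive constant times $n$. So
$\phi_m-\theta$ has nonzero derivative for large $n$. Also, $\log|\Psi|$
vanishes on the arc and has nonzero derivative in $y$ there. Hence
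$(\tau,y)\mapsto A(i\tau,y)\in\dC$ is a local diffeomorphism at each solution of
(\ref{eqnPhase}), and $N=|A|^2$ has a node at the corresponding point. Finally,
\[
 \theta(1/\kappa)-\theta(\kappa)
 \ \ge\ 4\sum_j\Bigl(\frac\pi2-\kappa t_j-\frac{\kappa}{t_j}\Bigr)
 \ \ge\ 2\pi n(1-2\kappa).
\]
So each of the $4l+2$ arcs carries at least $n(1-2\kappa)-O(1)$ nodes.

Altogether $N$ has at least $n(2l+1)(3-4\kappa)-O(1)$ real nodes. The quotient
of this number by $(a+1)(b+1)$ tends to $(3-4\kappa)\frac{2l+1}{2l+3}$ as
$n\to\infty$. It remains to take $\kappa$ small, $l$ large, and then $n$ large.
\end{proof}

\section{Blocks}\label{secBlocks}

We will deform functions several times while keeping their nodes. The
following lemma is the local part of Brusotti's classical theorem on the
independence of nodes.

\begin{Lem}\label{lemMove}
Let $\Omega$ be a finite disjoint union of balls of $\dC^2$ which are permuted
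by conjugation, and let $Z$ be the set of their centers. Let $F$ be a bounded
holomorphic function on $\Omega$ which is real, i.e.\ commutes with
conjugation, and has a node at each $z\in Z$. There are smaller concentric
balls $D_z$ such that the following holds for all holomorphic $G$ uniformly
close to $F$.
\begin{enumerate}
\item $G$ has exactly one critical point $z(G)$ in $D_z$. It is nondegenerate
and close to $z$. The critical value $v_z(G)$ is holomorphic in $G$, with
differential $E\mapsto E(z(G))$.
\item If $z$ and $G$ are real and the Hessian of $F$ at $z$ is positive
definite, then $G$ is strictly convex on the real part of $\overline{D_z}$.
\end{enumerate}
Moreover, let $F_\lambda\to F$ and $E_{j,\lambda}\to E_j$, $1\le j\le|Z|$, be
real bounded holomorphic functions which converge uniformly as $\lambda\to0$.
Assume that $\det(E_j(z))\ne0$. Then:
\begin{enumerate}
\item[(3)] For small $\lambda$ there are real numbers $c_j(\lambda)\to0$ such
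that $G_\lambda=F_\lambda+\sum_jc_j(\lambda)E_{j,\lambda}$ has a node at each
$z(G_\lambda)$. These nodes are independent for the span of the
$E_{j,\lambda}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Parts (1) and (2) follow from Cauchy's estimates and the implicit function
theorem. By (1), the equations $v_z=0$ in the unknowns $c_j$ have the
invertible Jacobian matrix $(E_j(z))$ in the limit. So they have a unique small
solution, which is real by uniqueness. Independence is an open condition.
\end{proof}

\begin{Lem}\label{lemIndep}
The singular points of a reduced curve $C\subset\dP^1\times\dP^1$ are
independent for $H^0(\cO(C))$.
\end{Lem}

\begin{proof}
Let $\nu:\tilde C\to C$ be the normalization and $\mathcal J$ the adjoint
ideal. The support of $\cO/\mathcal J$ is the singular set of $C$. Adjunction
gives an exact sequence
\[
 0\to\cO\to\mathcal J(C)\to
 \nu_*\bigl(\omega_{\tilde C}\otimes\nu^*\cO(2,2)\bigr)\to0 .
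\]
The two outer sheaves have no first cohomology, so $H^1(\mathcal J(C))=0$.
\end{proof}

We give a name to the polynomials which can be glued:

\begin{Def}
An {\bf $(a,b)$-block} is a nonnegative polynomial $F$ of bidegree $(2a,2b)$
together with a finite invariant set $Z\subset(\dC^*)^2$ of nodes of $F$, such
that $Z$ is independent for $H^0(\cO(2a,2b))$ and contains all real zeros of $F$
on $\dP^1\times\dP^1$.
\end{Def}

\begin{Exa}
By lemma \ref{lemIndep}, the polynomials $Q_{a,b}$ and $R_{a,b}$, with the
nodes found in section \ref{secSquares}, are $(a,b)$-blocks.\hfill$\Box$
\end{Exa}

The polynomial $N_{a,b}$ may have further real zeros, but they can be removed:

\begin{Lem}\label{lemBlock}
If a nonzero nonnegative polynomial $F$ of bidegree $(2a,2b)$ has $m$ nodes in
$\dR^2$, then there is an $(a,b)$-block whose set $Z$ consists of $m$ real
points.
\end{Lem}

\begin{proof}
Write the bihomogeneous form as $F=F_1F_2^2$ with $F_1$ reduced. Then $F_1$ is
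nonnegative, and $F_2$ does not vanish at a node of $F$. We restore the bidegree
by multiplying $F_1$ with general positive quadratic polynomials in $x$ and in
$y$. So we may assume that $F$ is reduced.

All real zeros of $F$ are singular points. Hence they are finite in number and
independent, by lemma \ref{lemIndep}. Let $Z$ be the set of the $m$ given nodes
and $Z_1$ the set of the other real zeros. We use local trivializations which
respect signs. By lemma \ref{lemMove}(1), the functions $v_z(G)$, $z\in Z$, and
$G(z_1)$, $z_1\in Z_1$, have independent differentials at $G=F$. So there is a
real analytic arc
\[
 F_\lambda=F+\lambda E+O(\lambda^2)\quad\text{with}\quad
 v_z(F_\lambda)=0,\quad F_\lambda(z_1)=\lambda .
\]

Let $\lambda>0$ be small. Since $F\ge0$ and $E(z_1)=1$, the polynomial
$F_\lambda$ is positive on a fixed neighborhood of $Z_1$. Near $z\in Z$ it is
positive except at its node, by lemma \ref{lemMove}(2). Elsewhere it is positive
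by compactness. A translation moves the nodes into $(\dR^*)^2$.
\end{proof}

\section{Gluing the Blocks}\label{secGlue}

We now use a variant of Viro's patchworking \cite{Viro}, as extended to
singular curves by Shustin \cite{Shu98}. Since the blocks are nonnegative, we
can leave gaps between their Newton polygons, and no matching along edges is
needed.

For $i,j\in\dN=\{0,1,\dots\}$ we call the set
\[
 T_{ij}:=\bigl(i(a+1),\,j(b+1)\bigr)+\{0,\dots,a\}\times\{0,\dots,b\}
\]
a \emph{tile}. The tiles form a partition of $\dN^2$. We write
$\xi=(\xi_1,\xi_2)$ and $\xi^\alpha=\xi_1^{\alpha_1}\xi_2^{\alpha_2}$.

\begin{Prop}\label{propGlue}
Let $\Gamma\subset\dN^2$ be finite with $0\in\Gamma$. Let $V$ be the span of the
monomials $\xi^{\alpha+\alpha'}$, $\alpha,\alpha'\in\Gamma$, and put
$W:=\sum_{\alpha\in\Gamma}\xi^{2\alpha}$. Assign an $(a,b)$-block $(F_T,Z_T)$ to
each tile $T\subset\Gamma$. Then there are a nonnegative $P\in V$ and an
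invariant set $Z\subset\dC^2$ of nodes of $P$ such that:
\begin{enumerate}
\item $Z$ has as many real and as many imaginary points as all the $Z_T$
together.
\item $Z$ is independent for $V$.
\item Outside any neighborhood of $Z\cap\dR^2$ in $\dR^2$, the quotient $P/W$ is
bounded below by a positive constant.
\end{enumerate}
\end{Prop}

\begin{proof}
Define $q_a:\dN\to\dN$ by $q_a(0)=0$ and
\[
 q_a(u+1)-q_a(u)=
 \begin{cases}
  2i, & i(a+1)\le u<i(a+1)+a,\\
  2i+1, & u=i(a+1)+a.
 \end{cases}
\]
Put $\omega(\alpha)=q_a(\alpha_1)+q_b(\alpha_2)$. The function
$\omega(\alpha)-2i\alpha_1-2j\alpha_2$ attains its minimum exactly on $T_{ij}$.

For $\lambda>0$ let $m_\alpha=\lambda^{\omega(\alpha)}\xi^\alpha$. For a tile
$T=T_{ij}$ with lower left corner $v$, put $m_T=m_v$ and introduce the
coordinates $\xi_T=(\lambda^{2i}\xi_1,\lambda^{2j}\xi_2)$. Then
$m_\alpha/m_T=\xi_T^{\alpha-v}$ for $\alpha\in T$. For $\alpha\notin T$, the
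quotient $m_\alpha/m_T$ tends to $0$ as $\lambda\to0$, uniformly for $\xi_T$ in
compact subsets of $(\dC^*)^2$. Consider
\[
 P_\lambda:=\sum_{T\subset\Gamma}m_T^2\,F_T(\xi_T)+{\sum_\alpha}'m_\alpha^2
 \ \in V,
\]
where the second sum runs over the points of $\Gamma$ which lie in no tile
$T\subset\Gamma$.

If $E$ is a fixed polynomial of bidegree $(2a,2b)$, then $m_T^2E(\xi_T)$ is a
linear combination, with constant coefficients, of the $m_\alpha m_{\alpha'}$
with $\alpha,\alpha'\in T$. So after division by $m_{T'}^2$ it tends to $0$ in the
coordinates of any other tile $T'$. In particular, $P_\lambda/m_T^2\to F_T$ in
the coordinates $\xi_T$.

We apply lemma \ref{lemMove}(3) to small balls around all the sets $Z_T$, each
in its own coordinates. For small $\lambda$ these balls are disjoint in the
$\xi$-plane. As correcting functions we take the $m_T^2E(\xi_T)$, where for each
$T$ the polynomial $E$ runs through $|Z_T|$ real polynomials with invertible
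evaluation matrix on $Z_T$. The limit matrix is block diagonal and invertible.
We obtain a polynomial $P$ of the same form as $P_\lambda$, with each $F_T$
replaced by a nearby $F_T'$, and a set $Z$ satisfying (1) and (2).

On the real part of each ball $\overline{D_z}$, the polynomial $P$ is positive
except at its node. Outside these balls we use that $F_T$ has no further zero on
the compact set $\dP^1(\dR)\times\dP^1(\dR)$. This gives a constant $c>0$ with
\[
 m_T^2\,F_T'(\xi_T)\ge c\sum_{\alpha\in T}m_\alpha^2
\]
for all $T$ and all small $\lambda$. Hence
$P\ge\min(c,1)\sum_{\alpha\in\Gamma}m_\alpha^2$ outside the balls. Fixing
$\lambda$, we get (3).
\end{proof}

\section{Generalization to Arbitrary Surfaces}\label{secX}

\subsection{From Monomials to Sections}

We compare sections with their leading monomials at a point. This idea
underlies the theory of Newton--Okounkov bodies \cite{KK,LM}, but we need no
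result from that theory. The additional point here is to keep the section
nonnegative on all of $X(\dR)$.

Fix $o\in U$ and a very ample power $B=L^{k_0}$. Choose a real basis
$\sigma_0,\sigma_1,\dots$ of $H^0(B)$ such that $\sigma_j(o)=0$ for $j\ge1$ and
such that $x=\sigma_1/\sigma_0$, $y=\sigma_2/\sigma_0$ are local coordinates at
$o$. Put $\sigma:=\sum\sigma_j^2$. Using a real local frame of $L$, we expand
sections of powers of $L$ as convergent series in $x,y$.

Give $x^{\alpha_1}y^{\alpha_2}$ the weight
$\operatorname{wt}\alpha=\alpha_1+\sqrt2\,\alpha_2$. A nonzero section has a
unique term of smallest weight. We call its exponent the \emph{leading
exponent}, and denote by $\Gamma_k$ the set of leading exponents of sections of
$L^k$. Gaussian elimination and multiplication give
\[
 |\Gamma_k|=h^0(L^k)=\tfrac12k^2L^2+O(k),\qquad
 \Gamma_k+\Gamma_{k'}\subset\Gamma_{k+k'} .
\]

\begin{Lem}\label{lemTiles}
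For fixed $a,b$, the set $\Gamma_k$ contains at least
$\dfrac{k^2L^2}{2(a+1)(b+1)}-O(k)$ tiles.
\end{Lem}

\begin{proof}
High powers of $L$ generate jets of any given order at $o$. So there is a $k_1$
such that $\Gamma_{k_1}$ contains $\{0,\dots,2a\}\times\{0,\dots,2b\}$. For
$\alpha\in\Gamma_{k-k_1}$, consider the tile whose lower left corner lies in
$\alpha+T_{00}$. It is contained in $\alpha+\Gamma_{k_1}\subset\Gamma_k$. Each
tile arises from at most $(a+1)(b+1)$ points $\alpha$.
\end{proof}

\begin{Prop}\label{propTransfer}
Assume that $M=L^{k-k_0}$ is globally generated. Let $P$ and $Z$ be as in
proposition \ref{propGlue}, for $\Gamma=\Gamma_{k-k_0}$. Then there are a
nonnegative section $f$ of $L^{2k}$ and an invariant set $Z_X$ of nodes of $f$
with the same numbers of real and imaginary points as $Z$. The set $Z_X$ is
independent for $H^0(M^2)$ and contains all real zeros of $f$, and these lie in
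$U$.
\end{Prop}

\begin{proof}
Choose a real basis $s_\alpha$, $\alpha\in\Gamma$, of $H^0(M)$ with leading terms
$x^{\alpha_1}y^{\alpha_2}$. For small $\lambda>0$ put
\[
 x=\lambda\xi_1,\qquad y=\lambda^{\sqrt2}\xi_2,\qquad
 u_\alpha=\lambda^{-\operatorname{wt}\alpha}s_\alpha .
\]
There is a $\kappa\in(0,\frac12)$ such that
$\operatorname{wt}\beta-\operatorname{wt}\alpha\ge2\kappa(1+|\beta|)$ whenever
$\alpha\in\Gamma$ and $\operatorname{wt}\beta>\operatorname{wt}\alpha$. Let
$\Delta_\lambda$ be the polydisc $|\xi_1|,|\xi_2|\le\lambda^{-\kappa}$, which
shrinks to $o$. The coefficients of $s_\alpha$ grow at most exponentially, so
\begin{equation}\label{eqnConv}
 \sup_{\Delta_\lambda}|u_\alpha-\xi^\alpha|\to0\qquad(\lambda\to0).
\end{equation}

Write $P=\Phi\bigl((\xi^\alpha)_{\alpha\in\Gamma}\bigr)$ with a real quadratic
form $\Phi$, and define
\begin{align*}
 \rho_\lambda&:=\lambda^{\kappa-2}\sigma_1^2+\lambda^{\kappa-2\sqrt2}\sigma_2^2
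   +\lambda^{-1}\sum_{j\ge3}\sigma_j^2,\\
 f_\lambda&:=\sigma\,\Phi(u)+\rho_\lambda\sum_{\alpha\in\Gamma}u_\alpha^2
   \ \in H^0(L^{2k}).
\end{align*}
The section $\rho_\lambda$ has two properties:
\begin{itemize}
\item For $\xi$ in a compact subset of $\dC^2$, we have
$\rho_\lambda/\sigma_0^2=\lambda^\kappa(\xi_1^2+\xi_2^2)+O(\lambda)\to0$.
\item $\rho_\lambda/\sigma\to+\infty$ uniformly on
$X(\dR)\setminus\Delta_\lambda$. Indeed, at such points in a fixed neighborhood of
$o$ we have $\rho_\lambda/\sigma_0^2\ge\lambda^{-\kappa}$. Outside this
neighborhood we use $\rho_\lambda\ge\lambda^{-1}\sum_{j\ge1}\sigma_j^2$.
\end{itemize}

By the first property and (\ref{eqnConv}), $f_\lambda/\sigma_0^2\to P$ on compact
subsets of the $\xi$-plane. Choose $|Z|$ real elements
$\Phi_j\bigl((\xi^\alpha)\bigr)$ of $V$ with invertible evaluation matrix on $Z$,
where the $\Phi_j$ are quadratic forms. We apply lemma \ref{lemMove}(3) with the
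correcting sections $\sigma\,\Phi_j(u)$. This gives a section
\[
 f=\sigma\,\Phi'(u)+\rho_\lambda\sum u_\alpha^2,\qquad \Phi'\to\Phi,
\]
and a set $Z_X$ of nodes of $f$ which is independent for the span of the
$\Phi_j(u)\in H^0(M^2)$.

It remains to check the sign of $f$. On the real part of each ball $D_z$ it is
positive except at the node. Since $M$ is globally generated, on all of $X(\dR)$
we can write
\[
 \frac{f}{\sigma\sum u_\alpha^2}
 =\frac{\Phi'(u)}{\sum u_\alpha^2}+\frac{\rho_\lambda}{\sigma}.
\]
The first summand is uniformly bounded. So the sum is positive outside
$\Delta_\lambda$, by the second property. On the real part of $\Delta_\lambda$, the
vector $(\xi^\alpha)$ has length at least $1$ because $0\in\Gamma$. By
(\ref{eqnConv}), the difference between the first summand and $P/W$ therefore
tends to $0$ uniformly. Hence it is positive outside the balls, by proposition
\ref{propGlue}(3). The second summand is nonnegative.
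\end{proof}

\subsection{Prescribing the Nodes}

So far the curve $f=0$ may be reducible and may have further imaginary
singularities. We remove both defects by the classical deformation argument of
Severi and Brusotti.

\begin{Lem}\label{lemSmooth}
Let $f$ and $Z_X$ have the properties stated in proposition \ref{propTransfer},
and let $Z'\subset Z_X$ be invariant. Arbitrarily close to $f$ there is a
nonnegative section whose curve has one node near each point of $Z'$ and no
other singular point.
\end{Lem}

\begin{proof}
By lemma \ref{lemMove}(1), the critical values $v_z$, $z\in Z_X$, have
independent differentials at $f$. So the equations $v_z=0$, $z\in Z'$, define a
germ $\Sigma$ of a complex submanifold of $H^0(L^{2k})$, which is invariant. Its
real points with $v_z>0$ for all real $z\in Z_X\setminus Z'$ form an open subset
$\Sigma^+$ of $\Sigma(\dR)$, with $f$ in its closure. They are nonnegative
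sections, by lemma \ref{lemMove}(2) and compactness.

The tangent space of $\Sigma$ at $G$ consists of the sections vanishing on
$Z'(G):=\{z(G):z\in Z'\}$. We claim that it has no base point $q\notin Z'(G)$.
For each $z\in Z'(G)$, choose $E_z\in H^0(M^2)$ which vanishes on
$Z'(G)\setminus\{z\}$ but not at $z$. If some $E_z(q)\ne0$, multiply this $E_z$ by a
section of $B^2$ which vanishes at $z$ but not at $q$. Otherwise, take a section
of $M^2$ which does not vanish at $q$, subtract a combination of the $E_z$ to make
it vanish on $Z'(G)$, and multiply by a section of $B^2$ which does not vanish at
$q$. This proves the claim.

Hence the set of pairs $(G,q)$ with $G\in\Sigma$, $G(q)=0$ and $q\notin Z'(G)$ is
a manifold. By Sard's theorem, the sections $G\in\Sigma$ with a singular point
outside $Z'(G)$ form a set of measure zero. Such a singular point lies outside
the balls $D_z$, $z\in Z'$. So this set of sections is analytic, by the proper
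mapping theorem. A proper analytic subset of $\Sigma$ contains no nonempty open
subset of $\Sigma(\dR)$. A general element of $\Sigma^+$ is therefore as required.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmMain}]
Take $a,b$ from theorem \ref{thmN}. We have three $(a,b)$-blocks: $Q_{a,b}$,
$R_{a,b}$, and the one obtained from $N_{a,b}$ by lemma \ref{lemBlock}. Divide
their numbers of real and of imaginary nodes by $2(a+1)(b+1)$. For a suitable
choice of $a,b$, the resulting pairs are, in each coordinate, at least
\[
 (0,2),\qquad(1,1),\qquad(\tfrac32,0)
\]
minus $\varepsilon/10$.

The point
\[
 (\mu_1,\mu_2):=\Bigl(\frac{r}{k^2L^2}+\frac\varepsilon3,\
                      \frac{2s}{k^2L^2}+\frac\varepsilon3\Bigr)
\]
satisfies $\mu_1+\mu_2\le2$ and $2\mu_1+\mu_2\le3$. So it is coordinatewise at
most a convex combination of the three pairs above. We distribute the three
blocks over the tiles in $\Gamma_{k-k_0}$ in these proportions, up to rounding.
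By lemma \ref{lemTiles} and propositions \ref{propGlue} and
\ref{propTransfer}, for large $k$ we get a section $f$ and a set $Z_X$ with at
least $r+\frac\varepsilon5k^2L^2$ real points and at least
$2s+\frac\varepsilon5k^2L^2$ imaginary points.

By lemma \ref{lemSmooth} with $Z'=Z_X$, we may assume that the curve $C$ of $f$
has no singular point outside $Z_X$. It is connected because it is ample, and it
has at most $L\cdot C=2kL^2$ components. So there is an invariant set
$Z_0\subset Z_X$ of at most $4kL^2$ nodes which contains a spanning tree of the
dual graph of $C$. For large $k$, we can choose an invariant set
$Z'\subset Z_X\setminus Z_0$ with exactly $r$ real and $2s$ imaginary points.
Apply lemma \ref{lemSmooth} to $Z'$. The new curve has the required nodes, and
they are independent. It has no other real point, since a real zero of a
nonnegative section is singular.

To see that it is irreducible, normalize the curves of the family $\Sigma$ at the
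nodes $Z'(G)$. This gives a proper flat family. Its central fiber is reduced, and
it is connected by the choice of $Z_0$. So the nearby fibers are connected. For
the new curve, this fiber is the normalization.
\end{proof}

\section{Upper Bounds}\label{secUpper}

We now check that theorem \ref{thmMain} is optimal. The inequalities are of
Petrovsky--Comessatti type, see \cite{DK}; for finite curves they are due to
\cite{CLR,BDIM}. We include the short argument in the form needed here. Put
\[
 h(k):=3k^2L^2+k\,L\cdot K_X+2h^{1,1}(X)-2q(X).
\]

\begin{Prop}\label{propUpper}
Let $L^k$ be very ample, and let $f$ be a nonnegative section of $L^{2k}$ with
exactly $r<\infty$ real zeros. Then $2r\le h(k)$. If the curve $f=0$ is nodal,
with $s$ pairs of imaginary nodes, then $2r+2s\le h(k)$.
\end{Prop}

\begin{proof}
Let $Y$ be the minimal resolution of the double cover of $X$ in the total space
of $L^k$ which is branched along a smooth or nodal curve in $|2kL|$. By
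\cite[V.22]{BHPV} and Kodaira vanishing, $q(Y)=q(X)$ and
\[
 e(Y)=2e(X)+2kL\cdot(2kL+K_X),\qquad
 \chi(\cO_Y)=2\chi(\cO_X)+\tfrac12kL\cdot(kL+K_X).
\]
Hence $h^{1,1}(Y)=h(k)$. For a real structure on $Y$, let $b_-$ be the dimension
of the $(-1)$-eigenspace of conjugation on $H^{1,1}(Y)$. The Lefschetz formula
reads
\[
 \chi(Y(\dR))=2+h(k)-2b_- .
\]
The classes of real divisors lie in this eigenspace. In particular, $b_-\ge1$.

Let $f_0$ be a general positive section of $L^{2k}$. For small $\lambda>0$ the
curve $f=\lambda f_0$ is smooth, and the subset $\{f\le\lambda f_0\}$ of $X(\dR)$
has the homotopy type of the $r$ zeros of $f$. So the real part of the cover
$w^2=\lambda f_0-f$ has Euler characteristic $2r$. This gives $2r\le h(k)$.

In the nodal case, take the resolution of $w^2=-f$. It has no real point, since
the exceptional curves over the real nodes are conics without real points. These
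$r$ curves, the $s$ sums of conjugate exceptional curves, and the pull-back of
$L$ are independent real divisor classes. So $b_-\ge r+s+1$, while
$2b_-=h(k)+2$.
\end{proof}

The equation of a finite curve has constant sign on each component of $X(\dR)$,
but the signs on different components may differ. This does not affect the
leading terms. By the Stone--Weierstrass theorem, each of the finitely many sign
patterns is realized by a section of a fixed power $B^{2j}$ without real zeros.
Multiplying by a general such section makes the equation nonnegative and keeps a
nodal curve nodal. So proposition \ref{propUpper} gives the second inequality in
(\ref{eqnNec}). The first one follows from the genus formula
\begin{equation}\label{eqnGenus}
 g=2k^2L^2+k\,L\cdot K_X+1-r-2s .
\end{equation}

\begin{Cor}\label{corDelta}\
\begin{enumerate}
\item If $g/(k^2L^2)\to\gamma\in(0,2)$, then $\delta_g(k)$ is given by
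(\ref{eqnDelta}).
\item The maximum number of real points on a finite curve in $|2kL|$, with
arbitrary singularities, is $(\frac32+o(1))k^2L^2$.
\end{enumerate}
\end{Cor}

\begin{proof}
The upper bounds in (1) follow from (\ref{eqnNec}), (\ref{eqnGenus}) and
$s\ge0$. For the lower bound, fix a small $\varepsilon>0$. Choose $r$ within
distance $2$ of $(\min(1+\gamma,2-\gamma)-2\varepsilon)k^2L^2$, with the parity
for which (\ref{eqnGenus}) has an integer solution $s$. For large $k$, we have
$s\ge0$, and $(r,s)$ satisfies the hypotheses of theorem \ref{thmMain}. Part (2)
follows from theorem \ref{thmMain} with $s=0$ and from proposition
\ref{propUpper}.
\end{proof}

In the plane, the bound $k^2+g+1$ of \cite{BDIM} does not require the curve to be
nodal. So there (\ref{eqnDelta}) also holds for irreducible finite curves with
arbitrary singularities.

\appendix
\section{On Cubature Formulas}

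Nonnegative polynomials with many independent zeros give lower bounds for the
number of points in cubature formulas; see \cite{dDK} for this well-known
principle. Fix a positive section $f_0$ of $L^{2k}$, and let $V_k$ be the space
of functions $f/f_0$ on $X(\dR)$, where $f$ is a real section of $L^{2k}$. By
Carath\'eodory's theorem, integration of $V_k$ against a finite positive measure
can be written as a positive combination of at most
$\dim V_k=2k^2L^2+O(k)$ point evaluations.

\begin{Cor}
There are finite positive measures on $X(\dR)$ for which every cubature formula
with positive weights that is exact on $V_k$ needs at least
$(\frac34-o(1))\dim V_k$ points.
\end{Cor}

\begin{proof}
Take $f$ from theorem \ref{thmMain} with $s=0$ and $r=(\frac32-o(1))k^2L^2$, and
consider the sum of the point masses at its real zeros. The integral of $f/f_0$
vanishes, so a formula with positive weights can only use these $r$ points. As
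they are independent, the weights are uniquely determined, and all $r$ points
occur.
\end{proof}

E.g., the polynomials of degree at most $d$ on the sphere $S^2$ form a space of
dimension $(d+1)^2$, and some measures need at least $(\frac34-o(1))d^2$ points.

\end{document}
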